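\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}

\begin{document}
\title{A Gaussian Limit for the Bivariate Current Status MLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For univariate current status data, the nonparametric maximum likelihood estimator (MLE) converges at rate $n^{1/3}$ to a multiple of Chernoff's distribution. For bivariate data, the same pointwise rate has been conjectured and no limit distribution is known. We show that the conjecture fails at almost every point. The correct normalization is $n^{1/3}/\sqrt{\log n}$, and the limit is a centered Gaussian distribution whose variance is explicit up to one universal constant. Convergence holds in Kolmogorov distance integrated over the point of estimation. The same theorem covers bivariate scale mixtures of uniform densities, and it yields the limit of the normalized Hellinger loss. The proof uses the representation of mixed shape constraints by nonnegative measures to split the error into independent contributions from rectangles of different aspect ratios.
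\end{abstract}

\section{Introduction}

We begin with the univariate problem. An event time $Z$ with distribution function $F_0$ and density $f$ is inspected once, at an independent time $T$ with density $g$. Only $T$ and $\ind\{Z\le T\}$ are recorded. Where $f$ and $g$ are continuous and positive, the MLE based on $n$ observations satisfies
\[
n^{1/3}\big(\hat F_n(x)-F_0(x)\big)\xrightarrow{d}\Big(\frac{4f(x)}{w(x)}\Big)^{1/3}\mathbb C,\qquad w=\frac g{F_0}+\frac g{1-F_0},
\]
where $\mathbb C$ has Chernoff's distribution \cite{GW92}. The Grenander estimator of a decreasing density has a limit of the same type \cite{PR69}.

Our aim is to find the bivariate counterpart. Two event times $(Z_1,Z_2)$ are now inspected at times $(T_1,T_2)$, and the MLE is taken over all bivariate distribution functions. Song \cite{Song} proved a local minimax lower bound of order $n^{-1/3}$. Gao and Wellner \cite{GaoW} proved a Hellinger upper bound of order $n^{-1/3}\log n$. Groeneboom \cite{Gro13} records the conjecture that the MLE converges locally at rate $n^{1/3}$, poses it as an open problem, and notes the absence of any distribution theory. Pavlides and Wellner \cite{PW} ask a parallel question about their multivariate Grenander estimator: is the pointwise rate $n^{1/3}$, or does it involve logarithms?

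We show that the bivariate limit is Gaussian:
\begin{equation}\label{intro}
\frac{n^{1/3}}{\sqrt{\log n}}\big(\hat F_n(x)-F_0(x)\big)\ \text{ is approximately }\ N\Big(0,\ \kappa^2\Big(\frac{f(x)}{w(x)}\Big)^{2/3}\Big).
\end{equation}
Here $\kappa\in(0,\infty)$ is universal, and $w(x)$ is $g(x)$ times the sum of the reciprocals of the four quadrant probabilities at $x$. The precise meaning of \eqref{intro} is that the Kolmogorov distance between the two sides tends to zero in $L^1(dx)$. It follows that the $n^{1/3}$ conjecture is false at almost every $x$.

Our starting point is the treatment of total concavity by Ki and Guntuboyina \cite{KG}. They express sign constraints on mixed differences through a nonnegative measure, and use the signs to bound the variation of a function on dyadic rectangles. We use their localization to control the likelihood near the boundary. We also exploit the fact that the restriction of a nonnegative measure to a rectangle is again nonnegative. The estimation problem therefore contains a copy of itself in every rectangle, whatever its aspect ratio.

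Dyadic rectangles of area $n^{-1/3}$ come in about $\frac13\log_2n$ shapes. We group these shapes into layers and let each layer choose its own measure. A subadditivity argument shows that this relaxation barely increases the maximum of the criterion. By strong concavity, the maximizer is then close to a sum of independent layers, and the classical central limit theorem applies.

Section \ref{model} defines the models, and Section \ref{nnls} introduces the Gaussian problem that determines $\kappa$. Section \ref{results} states the main results, and Section \ref{relations} discusses earlier work. All proofs are in Appendix \ref{proofs}.

\section{Quadrant Mixtures: Definitions and Assumptions}\label{model}

\subsection{Measure-Based Definition}

Let $S=[0,1]^2$, $I_1(t)=(-\infty,t]$ and $I_0(t)=(t,\infty)$. For a finite signed measure $\mu$ and a mark $\delta\in\{0,1\}^2$, put
\[
p_\mu(t,\delta)=\mu\big(I_{\delta_1}(t_1)\times I_{\delta_2}(t_2)\big).
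\]
Fix a nonempty $\cD\subseteq\{0,1\}^2$ and a function $g$ on $S$. Integrals over $S\times\cD$ use Lebesgue measure times counting measure. Let $\mathcal M$ be the set of finite nonnegative measures on $S$ with $\int gp_\mu=1$.

We observe i.i.d.\ pairs $O_i=(T_i,\Delta_i)$, $i\le n$, with density $gp_0$, where $p_0=p_{\mu_0}$ and $\mu_0\in\mathcal M$. The MLE $\hat\mu$ is any measurable maximizer of $\sum_i\log p_\mu(O_i)$ over $\mathcal M$. We write $\hat p=p_{\hat\mu}$.

\begin{example}[Current status data]\label{ex1}
Take $\cD=\{0,1\}^2$, and let $g$ be the density of the inspection times. Then $\mathcal M$ consists of the probability measures on $S$, and $\hat p(x,(1,1))=\hat F_n(x)$. Event times outside $S$ can be moved to the nearest point of $S$ without affecting the likelihood.
\end{example}

\begin{example}[Scale mixtures of uniforms]\label{ex2}
Take $\cD=\{(0,0)\}$, $g=1$ and $I_0(t)=[t,\infty)$. Then $\hat p$ is the estimator of \cite{PW}, with mixing distribution $z_1z_2\,\hat\mu(dz)$. Our proofs apply to either convention for $I_0$.
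\end{example}

\subsection{Assumptions}

Split $(0,1)$ at the points $2^{-k}$ and $1-2^{-k}$, $k\ge1$. We call a product of two of the resulting intervals a \emph{Whitney box}. We assume the following throughout.
\begin{itemize}
\item[(A1)] $g$ is continuous and positive on $S$.
\item[(A2)] On $(0,1)^2$, the measure $\mu_0$ has a continuous positive density $f$.
\item[(A3)] For $\delta\in\cD$, the function $p_0(\cdot,\delta)$ is continuous on $(0,1)^2$. Its values on any two touching Whitney boxes differ by at most a fixed factor.
\end{itemize}
Condition (A3) lets $p_0$ vanish at the boundary. It holds if $\mu_0$ has a density bounded above and below on $S$. It also holds for $f(x)=x_1+x_2$, so both designs simulated in \cite{Gro13} are covered. The local information is
\[
w(x)=\sum_{\delta\in\cD}\frac{g(x)}{p_0(x,\delta)}.
\]

\section{A Gaussian Nonnegative Least Squares Problem}\label{nnls}

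For a dyadic interval $I\subseteq[0,1]$, let $\psi_I$ equal $-|I|^{-1/2}$ on its left half, $|I|^{-1/2}$ on its right half, and zero elsewhere. A dyadic rectangle $R=I\times J$ has \emph{shape} $(i,j)$ if $|I|=2^{-i}$ and $|J|=2^{-j}$. Put
\[
\psi_R=\psi_I\otimes\psi_J,\qquad\lambda_R(z)=\int_{[z_1,1]\times[z_2,1]}\psi_R .
\]
The function $\lambda_R$ is a product of two tents. It vanishes off the interior of $R$, and $0\le\lambda_R\le|R|^{1/2}$. The Haar coefficient at $R$ of the distribution function of $\mu$ is $\int\lambda_R\,d\mu$.

For $M\ge2$, let $\cR_M$ be the set of dyadic rectangles with $0\le i,j<M$. Let $\zeta=(\zeta_R)_{R\in\cR_M}$ be i.i.d.\ standard normal. For a finite nonnegative measure $\mu$ on $S$, define
\begin{align*}
\theta_R(\mu)&=2^{3M/2}\int\lambda_R\,d(\mu-\Leb),\qquad R\in\cR_M,\\
J_M(\mu)&=\langle\zeta,\theta(\mu)\rangle-\tfrac12|\theta(\mu)|^2-\Gamma M2^M\big(\mu(S)-1\big).
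\end{align*}
Here $\Gamma$ is a large absolute constant, chosen in Appendix \ref{pf1}. The last term serves only to keep the mass bounded.

Each $\lambda_R$ is bilinear on the cells of the grid of mesh $2^{-M}$ and vanishes on $\partial S$. We can therefore move all mass to grid points, and delete the mass on $\partial S$, without changing $\theta$. Thus $J_M$ has a maximizer $\mu^*$ supported on interior grid points, which solves a finite nonnegative least squares problem. Write $J_M^*=J_M(\mu^*)$ and $\theta^*=\theta(\mu^*)$. First-order optimality gives
\begin{equation}\label{strong}
J_M(\mu)\le J_M^*-\tfrac12|\theta(\mu)-\theta^*|^2\qquad\text{for every }\mu\ge0 .
\end{equation}
The normalized fitted function is
\[
Y_M=2^{-M/2}\sum_{R\in\cR_M}\theta_R^*\psi_R,
\]
extended by zero outside $S$. Throughout, $\|\cdot\|$ denotes the $L^2$ norm.

\begin{proposition}\label{clt}
There is $v\in(0,\infty)$ such that, as $M\to\infty$, $\E\|Y_M\|^2/M\to v$ and $\|Y_M\|^2/M\to v$ in probability. If $U$ is uniform on $S$ and independent of $\zeta$, then $Y_M(U)/\sqrt M\xrightarrow{d}N(0,v)$.
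\end{proposition}

We define $\kappa^2=v/(3\log2)$. Theorem \ref{main} below implies that $\kappa$ does not depend on $\Gamma$.

The criterion $J_M$ ignores the part of a distribution function that depends on only one coordinate. The next result shows that $Y_M$ is nevertheless approximately realized by an admissible perturbation.

\begin{proposition}\label{cutoff}
There are continuous $\chi_M:S\to[0,1]$, vanishing near $\partial S$, such that $\nu_M=\chi_M\cdot(\mu^*-\Leb)$ has the following properties. For every $\delta$ and every bounded Borel set $E\subset\R^2$,
\[
\sup_t|p_{\nu_M}(t,\delta)|=o_p(1),\qquad\big\|2^Mp_{\nu_M}(\cdot,\delta)-(-1)^{\delta_1+\delta_2}Y_M\big\|_{L^2(E)}=o_p(\sqrt M).
\]
\end{proposition}

\section{Theoretical Results}\label{results}

\subsection{Limit Distribution}

Put $a_n=n^{-1/3}\sqrt{\log n}$ and $\sigma(x)=\kappa\,(f(x)/w(x))^{1/3}$. Let $\Phi$ be the standard normal distribution function.

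\begin{theorem}\label{main}
Under (A1)--(A3), for every $\delta\in\cD$,
\[
\int_{(0,1)^2}\sup_{y\in\R}\bigg|\P\bigg(\frac{\hat p(x,\delta)-p_0(x,\delta)}{a_n\,\sigma(x)}\le y\bigg)-\Phi(y)\bigg|\,dx\longrightarrow0 .
\]
\end{theorem}

Convergence in $L^1(dx)$ gives almost everywhere convergence along a subsequence, so the following is immediate.

\begin{corollary}\label{cor}
Every sequence of sample sizes has a subsequence along which
\[
a_n^{-1}\big(\hat p(x,\delta)-p_0(x,\delta)\big)\xrightarrow{d}N\big(0,\sigma^2(x)\big)\qquad\text{for almost every }x .
\]
In particular, for almost every $x$, the sequence $n^{1/3}(\hat p(x,\delta)-p_0(x,\delta))$ is not bounded in probability.
\end{corollary}

In Example \ref{ex1}, this answers Groeneboom's question in the negative. For smooth models, the plug-in estimator of \cite{Gro13} attains the rate $n^{1/3}$, so the MLE loses a factor $\sqrt{\log n}$ to it. In Example \ref{ex2}, we have $\sigma=\kappa\,(p_0\,\partial_1\partial_2p_0)^{1/3}$. The corollary rules out the $n^{1/3}$ alternative of \cite{PW} for the bivariate MLE.

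Theorem \ref{main} does not assert convergence at a prescribed point along all sample sizes. It allows an exceptional set of points that depends on $n$ and has vanishing area. We also have no closed form for $\kappa$, and our proof is specific to two dimensions.

\subsection{Hellinger Loss}

The same argument identifies the global loss, including its constant.

\begin{theorem}\label{hell}
Under (A1)--(A3), in probability,
\[
a_n^{-2}\int_{S\times\cD}\big(\sqrt{g\hat p}-\sqrt{gp_0}\big)^2\longrightarrow\frac{\kappa^2}4\int_S(f^2w)^{1/3}<\infty .
\]
\end{theorem}

\section{Relations to Ki and Guntuboyina and to Other Work}\label{relations}

Ki and Guntuboyina \cite{KG} prove risk bounds for least squares over totally concave functions, which are built from products of hinges and nonnegative measures. They do not study censored data or limit distributions. Our models replace hinges by indicators, as does the entirely monotone regression of \cite{FGS}. Lemma \ref{apriori} adapts to likelihoods the dyadic localization behind Theorems 1 and 5 of \cite{KG}.

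The closest results on our two estimators are the Hellinger upper bounds of Gao and Wellner \cite{GaoW} and of Kim, Kur and Guntuboyina \cite{KKG}. These give $n^{-1/3}$ up to logarithms and rest on entropy estimates. The entropy of distribution functions is tied to small balls of the Brownian sheet \cite{BGL}. The order of the small ball probability is known in dimension two \cite{Tal} and, more recently, in all dimensions \cite{BNU}. Such estimates give neither constants nor distributions.

Two further ideas are borrowed. Combining subadditivity with strong concavity to compare optimizers at different scales is standard in stochastic homogenization \cite{DM,AKM}. There one subdivides space, whereas we subdivide the range of aspect ratios. The Riesz product that shows $\kappa>0$ goes back to Hal\'asz \cite{Hal} and Temlyakov \cite{Tem}.

\appendix
\section{Proofs}\label{proofs}

The positive constants $C,c$ may change between occurrences. We abbreviate ``with probability tending to one'' to w.h.p. A set of shapes is identified with the set of rectangles having those shapes.

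\subsection{Proofs of Propositions in Section \ref{nnls}}

\subsubsection{Proof of Proposition \ref{clt}}\label{pf1}

Put $\beta_M=M2^M$. For a set of shapes $\cS\subseteq\cR_M$, let
\[
W_\cS=2^{3M/2}\sup_z\Big|\sum_{R\in\cS}\zeta_R\lambda_R(z)\Big| .
\]
The supremum is attained at one of fewer than $4^M$ interior grid points. At each point, at most one rectangle of each shape contributes. Hence
\begin{equation}\label{sup}
\Big|\sum_{R\in\cS}\zeta_R\theta_R(\mu)\Big|\le(1+\mu(S))W_\cS,\qquad\E W_\cS^2\le CM8^M\sum_{(i,j)\in\cS}2^{-i-j}.
\end{equation}
For $k\ge0$, let $\cS_k$ consist of the shapes in $\cR_M$ with $i+j>M+k$. Then
\begin{equation}\label{tail}
\E W_{\cS_k}^2\le C2^{-k}\beta_M^2,\qquad\#(\cR_M\setminus\cS_k)\le C2^k\beta_M,
\end{equation}
where $\#$ counts rectangles.

\medskip\noindent\textbf{Step 1: Preliminary bounds.}
The Gaussian variables defining $W_{\cS_0}$ have variance at most $M4^M$. We can therefore fix $\Gamma\ge1$ so that $\P(W_{\cS_0}>\Gamma\beta_M/2)\le2^{-10M}$ for all $M$.

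We have $J_M^*\ge J_M(\Leb)=0$ and $\zeta_R\theta_R-\theta_R^2/2\le\zeta_R^2-\theta_R^2/4$. On the event $W_{\cS_0}\le\Gamma\beta_M/2$, these facts and \eqref{sup} give
\[
J_M^*+\tfrac14|\theta^*|^2+\tfrac12\Gamma\beta_M\mu^*(S)\le\sum_{R\notin\cS_0}\zeta_R^2+\tfrac32\Gamma\beta_M .
\]
On the complement, the same inequality holds with the sum taken over all of $\cR_M$. Using Cauchy--Schwarz on the complement, we obtain
\begin{equation}\label{moments}
\E J_M^*+\E|\theta^*|^2\le C\beta_M,\qquad\E\mu^*(S)^2\le C,\qquad\mu^*(S)\le C\ \text{ w.h.p.}
\end{equation}

For fixed $R$, it follows that $\int\lambda_R\,d(\mu^*-\Leb)=2^{-3M/2}\theta^*_R=o_p(1)$. The $\lambda_R$ span a dense subspace of the continuous functions vanishing on $\partial S$. So, for every such function $\phi$,
\begin{equation}\label{vague}
\int\phi\,d\mu^*=\int_S\phi+o_p(1),\qquad\text{and consequently}\qquad\mu^*(S)\ge1-o_p(1).
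\end{equation}

\medskip\noindent\textbf{Step 2: Relaxation into layers.}
Fix $2\le D\le M$. For $0\le b<\lfloor M/D\rfloor$, let layer $b$ consist of the shapes with
\[
bD\le i<(b+1)D,\qquad M-(b+1)D\le j<M-bD .
\]
The layers are disjoint. Partition the square into half-open dyadic rectangles $Q$ of shape $(bD,M-(b+1)D)$, so that $|Q|=2^{D-M}$. The affine map from $Q$ to the unit square carries the rectangles of layer $b$ inside $Q$ onto $\cR_D$.

Let $\mu_Q$ be the image of $\mu^*|_Q/|Q|$ under this map. If $R$ is carried to $R'$, then $\lambda_R$ is carried to $|Q|^{1/2}\lambda_{R'}$. Since $2^{3M/2}|Q|^{3/2}=2^{3D/2}$, the coefficient $\theta_R^*$ equals $\theta_{R'}(\mu_Q)$ in the problem of size $D$. The mass terms also add up within a layer:
\[
\sum_Q\Gamma D2^D(\mu_Q(S)-1)=\Gamma D2^M(\mu^*(S)-1).
\]
Thus layer $b$ contributes $\sum_QJ_Q(\mu_Q)$ to $J_M^*$, where $J_Q$ is the copy of $J_D$ built from the noise variables of layer $b$ in $Q$. These copies are independent over all pairs $(b,Q)$.

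Let $\cT$ be the set of shapes in $\cR_M$ that belong to no layer. Let $\theta^{(D)}$ collect the maximizing coefficients of all the $J_Q$, with zeros on $\cT$. Applying \eqref{strong} to each $J_Q$, and \eqref{sup} to $\cT\cap\cS_0$, gives
\begin{equation}\label{relax}
J_M^*+\tfrac14|\theta^*-\theta^{(D)}|^2\le\sum_{b,Q}J_Q^*+\sum_{R\in\cT\setminus\cS_0}\zeta_R^2+(1+\mu^*(S))W_{\cT\cap\cS_0}+\Gamma D2^M .
\end{equation}
The last term bounds the unused share of the mass term.

To count $\cT$, put $j'=M-1-j$. A shape lies in a layer exactly when $\lfloor i/D\rfloor=\lfloor j'/D\rfloor<\lfloor M/D\rfloor$. So, for each integer $k$, at most $|k|M/D+D$ shapes of $\cT$ satisfy $i+j=M-1+k$. Summing over $k$ yields
\[
\#(\cT\setminus\cS_0)\le C2^M(M/D+D),\qquad\sum_{(i,j)\in\cT\cap\cS_0}2^{-i-j}\le C2^{-M}(M/D+D).
\]

Put $j_M=\E J_M^*/\beta_M\ge0$ and $Y_{M,D}=2^{-M/2}\sum_R\theta_R^{(D)}\psi_R$. There are $\lfloor M/D\rfloor2^{M-D}$ pairs $(b,Q)$. Taking expectations in \eqref{relax} and using \eqref{sup} and \eqref{moments}, we get
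\[
j_M+\frac{\E\|Y_M-Y_{M,D}\|^2}{4M}\le j_D+C\Big(\frac1D+\frac DM\Big)^{1/2}.
\]
Hence $\limsup_Mj_M\le\liminf_Dj_D$, and $j_M$ has a finite limit $j_\infty$. The same inequality now shows that
\begin{equation}\label{close}
\lim_{D\to\infty}\limsup_{M\to\infty}\frac{\E\|Y_M-Y_{M,D}\|^2}M=0 .
\end{equation}

\medskip\noindent\textbf{Step 3: The limit distribution.}
Write $Y_{M,D}=\sum_bY^{(b)}$ according to layers. The summands are orthogonal. On each $Q$ of layer $b$, the function $Y^{(b)}$ is an independent copy of $Y_D$ composed with the affine map of $Q$.

Put $v_D=\E\|Y_D\|^2/D$. By the law of large numbers, $\|Y_{M,D}\|^2/M\to v_D$ in mean as $M\to\infty$. By \eqref{close}, $\limsup_M|\sqrt{v_M}-\sqrt{v_D}|\to0$ as $D\to\infty$. Therefore $v_M$ has a finite limit $v$, and $\|Y_M\|^2/M\to v$ in probability.

The value $Y_D(x)$ depends only on the first $D$ binary digits of each coordinate of $x$. So $Y^{(b)}(U)$ evaluates a copy of $Y_D$ at the digits $bD+1,\dots,(b+1)D$ of $U_1$ and the digits $M-(b+1)D+1,\dots,M-bD$ of $U_2$. These sets of digits are disjoint for different $b$. Conditionally on $U$, the copies selected in the different layers are i.i.d., with a law that does not depend on $U$.

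The variables $Y^{(b)}(U)$ are therefore i.i.d.\ with the law of $Y_D(U)$. This law has mean zero, because $\int Y_D=0$, and variance $Dv_D$. Thus $Y_{M,D}(U)/\sqrt M\xrightarrow{d}N(0,v_D)$, and \eqref{close} gives $Y_M(U)/\sqrt M\xrightarrow{d}N(0,v)$.

\medskip\noindent\textbf{Step 4: Positivity of $v$.}
For a dyadic $R$ of area $2^{2-M}$, let $R^-\in\cR_M$ be its lower left quarter. Put $\epsilon_R=\operatorname{sign}\zeta_{R^-}$ and $h_R=|R|^{1/2}\psi_R$. The signs $\epsilon_R$ are independent. For $0<\alpha<1$, let $\mu$ have the nonnegative density
\[
\prod_{i=0}^{M-2}\Big(1+\alpha\sum_{R\text{ of shape }(i,M-2-i)}\epsilon_Rh_R\Big).
\]
A product of functions $h_R$ from distinct factors is either zero or $\pm h_{R'}$, where $R'$ is the intersection of the rectangles. If the largest and smallest indices $i$ involved differ by $l$, then $|R'|=2^{2-M-l}$. In particular, $\mu(S)=1$.

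The integral of $h_{R'}$ over $[0,t_1]\times[0,t_2]$ is at most $|R'|$ in absolute value, and vanishes unless $t\in R'$. For fixed $t$, each set of indices therefore contributes one term to the distribution function $F(t)$ of $\mu-\Leb$. There are at most $M2^l$ sets with a given $l$, and distinct products of signs are orthonormal. Bessel's inequality gives
\[
\E|\theta(\mu)|^2\le8^M\E\|F\|^2\le C8^M\alpha^2\sum_{l\ge0}M2^l4^{-M-l}\le C\alpha^2\beta_M .
\]
Only terms with a single sign contribute to $\E\langle\zeta,\theta(\mu)\rangle$. We have $h_R=1$ on $R^-$ and $\int\lambda_{R^-}=2^{-3M/2}/16$, so
\[
\E\langle\zeta,\theta(\mu)\rangle=\frac\alpha{16}\sqrt{2/\pi}\,(M-1)2^{M-2}.
\]
Choosing $\alpha$ small shows that $j_\infty>0$.

On the other hand, split $\langle\zeta,\theta^*\rangle$ into $\cS_k$ and its complement. By \eqref{sup}--\eqref{vague} and Cauchy--Schwarz, $j_\infty\le C2^{k/2}\sqrt v+C2^{-k/2}$ for every $k$. Hence $v>0$. \qed

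\subsubsection{Proof of Proposition \ref{cutoff}}

Let $F$ be the distribution function of $\nu=\mu^*-\Leb$. The distribution function of $\mu^*$ is constant on grid cells, while $t_1t_2$ varies by $O(2^{-M})$ on each cell. Hence, almost everywhere on $S$,
\[
2^MF(t)=Y_M(t)+O(1)+F_1(t_1)+F_2(t_2)
\]
for some functions $F_1,F_2$.

Fix a smooth $\chi_0:\R\to[0,1]$ with compact support in $(0,1)$, and put $\chi=\chi_0\otimes\chi_0$. Define
\[
\mathsf T_1u(t)=\chi_0(t)u(t)-\int_{-\infty}^t\chi_0'u,\qquad\mathsf T_0u(t)=\chi_0(t)u(t)+\int_t^\infty\chi_0'u .
\]
Integration by parts gives, almost everywhere on $\R^2$,
\[
p_{\chi\nu}(\cdot,\delta)=(-1)^{\delta_1+\delta_2}(\mathsf T_{\delta_1}\otimes\mathsf T_{\delta_2})F .
\]
Both operators annihilate constants, so $F_1$ and $F_2$ drop out. Each operator is multiplication by $\chi_0$ plus a compact operator $\mathsf K:L^2(0,1)\to L^2(-\rho,\rho)$, for any fixed $\rho>1$.

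We claim that $\|(\mathsf K\otimes\mathrm{Id})Y_M\|=o_p(\sqrt M)$. By compactness, it is enough to prove this with $\mathsf K$ replaced by the projection onto finitely many Haar levels. That projection annihilates all but a bounded number of the layers of $Y_{M,D}$, so the claim follows from \eqref{close}. The same holds in the second coordinate. Therefore
\[
\big\|2^Mp_{\chi\nu}(\cdot,\delta)-(-1)^{\delta_1+\delta_2}\chi Y_M\big\|_{L^2((-\rho,\rho)^2)}=o_p(\sqrt M).
\]

By \eqref{vague}, $\chi\mu^*$ converges weakly in probability to $\chi\,\Leb$. The limit has a continuous distribution function, so $\sup|p_{\chi\nu}|=o_p(1)$.

Finally, Proposition \ref{clt} gives convergence in distribution and of second moments, so $Y_M(U)^2/M$ is uniformly integrable. Hence $\sup_M\E\|(1-\chi)Y_M\|^2/M\to0$ as $\chi\uparrow1$ on $(0,1)^2$. Letting $\chi=\chi_M\uparrow1$ and $\rho\to\infty$ sufficiently slowly completes the proof. \qed

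\subsection{Proofs of Theorems in Section \ref{results}}\label{pf2}

Put $b_n=n^{1/3}\log n=na_n^2$. Let $P$ be the law of $O_1$ and $P_n$ the empirical measure. For $r_\mu=p_\mu/p_0$ and $E\subseteq S\times\cD$, define
\[
\Lambda_E(\mu)=nP_n(\ind_E\log r_\mu)-nP\big(\ind_E(r_\mu-1)\big),\qquad H_E^2(\mu)=P\big(\ind_E(\sqrt{r_\mu}-1)^2\big).
\]
We omit $E$ when it is the whole space. A subset of $S$ used in place of $E$ stands for its product with $\cD$. Since $\log s\le s-1$, the MLE maximizes $\Lambda$ over all finite nonnegative measures. We also write
\[
\hat h=\hat p-p_0,\qquad\cL(h)=n(P_n-P)(h/p_0),\qquad\cQ(h)=n\int\frac g{p_0}h^2 .
\]

For a rectangle $B$, let $\psi_R^B$ be the Haar functions transported to $B$ and normalized in $L^2(B)$. Let $\cV(V)$ be the class of signed mixtures of indicators of subrectangles of $B$, with mixing measure of total variation at most $V$. The sides of these subrectangles may be open or closed. Averaging over the cells of a product grid preserves $\cV(V)$. Hence the projection onto the span of $\{\psi^B_R:R\in\cR_M\}$ maps $\cV(V)$ into $\cV(4V)$.

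The next three lemmas are proved in Appendix \ref{pf3}.

\begin{lemma}\label{emp}
Let $E=B\times\{\delta\}$, and suppose that $q/C_1\le p_0\le C_1q$ on $E$ for a number $q>0$. Put $N=nq|B|$. Let $\phi$ be $1$-Lipschitz, $1\le V\le n^2$ and $n^{-2}\le\gamma\le n^2$. Define
\[
\Xi(u)=n(P_n-P)\big(\ind_E\,\phi(qu/p_0)\big)-\frac{\gamma N}{|B|}\int_Bu^2 .
\]
Then the following hold, with $C$ depending only on $C_1$ and the model.
\begin{enumerate}
\item[(a)] $\E\sup_{u\in\cV(V)}\Xi(u)\le C(V^2N/\gamma)^{1/3}\log n+C(V+1/\gamma)\log^3n$.
\item[(b)] Let $2^M\le n$. If the supremum is restricted to $u$ orthogonal to $\psi_R^B$ for all $R\in\cR_M$, its expectation is at most $C2^M/\gamma+CV(N2^{-M}\log n)^{1/2}+CV\log^3n$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{quad}
Let $E=B\times\{\delta\}$, possibly depending on $n$, with $|B|$ and $\inf_Ep_0$ bounded away from zero. Let $h_n$ be random functions supported on $E$, with $h_n\in\cV(V_n)$, $V_n=O_p(1)$ and $n\|h_n\|^2=O_p(b_n)$.
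\begin{enumerate}
\item[(a)] If $h_n=\ind_E(p_{\mu_n}-p_0)$ and $\sup|h_n|=o_p(1)$, then $\Lambda_E(\mu_n)=\cL(h_n)-\frac12\cQ(h_n)+o_p(b_n)$.
\item[(b)] If $n\|h_n\|^2=o_p(b_n)$, then $\cL(h_n)=o_p(b_n)$.
\item[(c)] If $2^M\asymp n^{1/3}$ and $h_n$ is orthogonal to $\psi^B_R$ for all $R\in\cR_M$, then $\cL(h_n)=o_p(b_n)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{apriori}
We have $nH^2(\hat\mu)=O_p(b_n)$. There is also $c_0>0$ such that $\Lambda_E(\hat\mu)+c_0nH_E^2(\hat\mu)$ is w.h.p.\ bounded above by a nonnegative variable with mean at most
\begin{enumerate}
\item[(a)] $C\eta^{1/3}b_n+o(b_n)$, if $E=S\setminus[\eta,1-\eta]^2$ with $\eta=2^{-k}$;
\item[(b)] $C_\eta|E|^{1/3}b_n+o(b_n)$, if $E$ is a rectangle in $[\eta,1-\eta]^2$.
\end{enumerate}
\end{lemma}

Each $\hat p(\cdot,\delta)$ is monotone in each coordinate, and $p_0$ is continuous. So Lemma \ref{apriori} also implies that $\hat h\to0$ in probability, uniformly on compact subsets of $(0,1)^2$.

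We use the following coupling result.

\begin{theorem}[Yurinskii; see Section 10.4 of \cite{Pol}]\label{yur}
Let $X_1,\dots,X_n$ be independent centered vectors in $\R^d$. For $t>0$, put $\omega=dt^{-3}\sum_i\E|X_i|^3$. On an extension of the probability space, there is a centered Gaussian vector $X$ with the covariance of $\sum_iX_i$ such that
\[
\P\Big(\Big|\sum_iX_i-X\Big|>3t\Big)\le C\omega\,(1+|\log\omega|/d).
\]
\end{theorem}

\subsubsection{Proof of Theorem \ref{main}}

\noindent\textbf{Step 1: A partition.}
Fix a small $\eta=2^{-k}$ and put $\Omega=[\eta,1-\eta]^2$. Given $\varepsilon\in(0,1)$, divide $\Omega$ into finitely many squares $A$ on which $f$ and each $g/p_0(\cdot,\delta)$ vary by a factor of at most $1+\varepsilon$. Put $f_A=\max_Af$. Let $w_{A,\delta}$ be the value of $g/p_0(\cdot,\delta)$ at the center of $A$, and put $w_A=\sum_\delta w_{A,\delta}$.

Given a small $\ell>0$ and large $n$, choose $\ell_A\in[\ell/2,\ell]$ such that
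\begin{equation}\label{tune}
(nw_Af_A^2)^{1/3}\ell_A^2=2^M\qquad\text{for an integer }M=M_A .
\end{equation}
For $\tau\in[0,1]^2$, keep those squares $B$ of the grid $\ell_A(\tau+\mathbb Z^2)$ that lie in $A$. Let $G$ be the union of all kept squares. Their number stays bounded as $n\to\infty$. Moreover, $M=\frac13\log_2n+O(1)$, and $\sum_B\beta_M\le C_\eta b_n$ for large $n$.

We write $X=o_*(b_n)$ if, for every $s>0$,
\[
\lim_{\eta\to0}\ \limsup_{\varepsilon\to0}\ \limsup_{\ell\to0}\ \limsup_{n\to\infty}\ \sup_\tau\P(|X|>sb_n)=0 .
\]
All the estimates below are uniform in $\tau$.

Each set $A\setminus G$ is a union of at most four rectangles of area at most $\ell$. Lemma \ref{apriori} therefore gives
\begin{equation}\label{outside}
\Lambda_{G^c}(\hat\mu)+c_0nH^2_{G^c}(\hat\mu)\le o_*(b_n).
\end{equation}
Let $\cQ_0$ be $\cQ$ with the weights on $A$ replaced by $w_{A,\delta}$. For functions supported on $G$, we have $|\cQ-\cQ_0|\le\varepsilon\cQ_0$. By Lemma \ref{apriori} and uniform consistency, $\cQ_0(\ind_G\hat h)=O_p(b_n)$, with constants that do not depend on $\varepsilon$ or $\ell$.

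\medskip\noindent\textbf{Step 2: Gaussian noise.}
For each kept square $B\subseteq A$ and each $R\in\cR_M$, put
\[
e^B_R(t,\delta)=(-1)^{\delta_1+\delta_2}(nw_A)^{-1/2}\psi_R^B(t),\qquad\xi_R^B=\cL(e_R^B).
\]
The functions $e_R^B$ are orthonormal for $\cQ_0$. So the covariance of $\xi$ is a matrix with spectrum in $[1-\varepsilon,1+\varepsilon]$, minus a nonnegative matrix of rank at most one that comes from centering.

Let $k=\lceil\log_2(1/\varepsilon)\rceil$, and call $(B,R)$ \emph{coarse} if $R\notin\cS_k$. By \eqref{tail}, there are $d\le C_\eta b_n/\varepsilon$ coarse indices. One observation contributes a vector of squared norm $O(b_n/n)$ to the coarse part of $\xi$. In Theorem \ref{yur}, the choice $t=n^{1/8}=o(\sqrt{b_n})$ thus gives $\omega=O(b_n^{5/2}n^{-7/8})\to0$.

Write the resulting Gaussian vector as $\Sigma^{1/2}\zeta$, with $\zeta$ standard normal. By interlacing, all but at most one eigenvalue of $\Sigma$ lie in $[1-\varepsilon,1+\varepsilon]$. Hence
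\[
\E|\Sigma^{1/2}\zeta-\zeta|^2\le\varepsilon^2d+1\le C_\eta\varepsilon b_n+1 .
\]
Complete $\zeta$ by independent standard normal variables at the remaining indices.

For each $B$, \eqref{tail} gives $\E W_{\cS_k}\le C\sqrt\varepsilon\beta_M$. The same bound holds with $\xi^B$ in place of $\zeta^B$, up to an additional $O(M^3)$. To see this, fix a grid point $z$. Then $2^{3M/2}\sum_{R\in\cS_k}\xi^B_R\lambda_R(z)$ is a sum of independent centered terms of size $O(M^2)$, with at most twice the Gaussian variance. Bernstein's inequality and a union bound over the grid give the claim.

We now use Cauchy--Schwarz on the coarse indices and \eqref{sup} on the others. This yields
\begin{equation}\label{replace}
\sum_B\langle\xi^B-\zeta^B,\theta(\mu_B)\rangle=o_*(b_n)
\end{equation}
for any random measures $\mu_B\ge0$ such that $\mu_B(S)\le C$ w.h.p.\ and $\sum_B|\theta(\mu_B)|^2=O_p(b_n)$, with constants that do not depend on $\varepsilon$ or $\ell$.

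Let $J_B$, $J_B^*$, $\mu_B^*$, $\theta^{B*}$, $Y^B$ and $\nu^B$ be the objects of Section \ref{nnls} built from $\zeta^B$. Define
\[
\bar h=\sum_B\sum_{R\in\cR_M}\theta_R^{B*}e_R^B .
\]
If $x\in B$ has relative position $x'\in S$ within $B$, then \eqref{tune} gives
\begin{equation}\label{patch}
\bar h(x,\delta)=(-1)^{\delta_1+\delta_2}\Big(\frac{f_A}{nw_A}\Big)^{1/3}Y^B(x')=(-1)^{\delta_1+\delta_2}f_A|B|\,2^{-M}Y^B(x').
\end{equation}

\medskip\noindent\textbf{Step 3: An upper bound for the likelihood.}
Map the restriction of $(\hat\mu-\mu_0)/(f_A|B|)$ to the interior of $B$ affinely into $S$, and add $\Leb$. Call the result $\hat\mu_B$. It is nonnegative because $f\le f_A$ on $B$. Uniform consistency gives $\hat\mu_B(S)=1+o_p(1)$.

By \eqref{tune}, the coefficient of $\hat h(\cdot,\delta)$ at $\psi_R^B$ equals
\[
(-1)^{\delta_1+\delta_2}f_A|B|^{3/2}\int\lambda_R\,d(\hat\mu_B-\Leb)=(-1)^{\delta_1+\delta_2}(nw_A)^{-1/2}\theta_R(\hat\mu_B).
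\]
We can therefore write
\[
\ind_G\hat h=\sum_B\sum_{R\in\cR_M}\theta_R(\hat\mu_B)e_R^B+h^\perp,
\]
where each $h^\perp(\cdot,\delta)$ is orthogonal to all these $\psi_R^B$. On each $B$, both $\hat h$ and $h^\perp$ lie in $\cV(O_p(1))$. Lemma \ref{quad}(c) gives $\cL(h^\perp)=o_p(b_n)$.

Lemma \ref{quad}(a), \eqref{replace} and \eqref{strong} now yield
\begin{align}
\Lambda_G(\hat\mu)&=\sum_BJ_B(\hat\mu_B)-\tfrac12\cQ_0(h^\perp)+o_*(b_n)\notag\\
&\le\sum_BJ_B^*-\tfrac12\cQ_0(\ind_G\hat h-\bar h)+o_*(b_n).\label{upper}
\end{align}
In the first line, the mass terms of the $J_B$ are $o_p(b_n)$ because $\hat\mu_B(S)=1+o_p(1)$.

\medskip\noindent\textbf{Step 4: A matching lower bound.}
Transport $\nu^B$ to $B$, and put
\[
\tilde\mu=\mu_0+(1-\varepsilon)\sum_Bf_A|B|\,\nu^B,\qquad\tilde h=p_{\tilde\mu}-p_0 .
\]
The measure $\tilde\mu$ is nonnegative because $(1-\varepsilon)f_A\le f$ on $A$. Proposition \ref{cutoff} and \eqref{patch} give
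\[
\sup|\tilde h|=o_p(1),\qquad n\|\tilde h-(1-\varepsilon)\bar h\|^2=o_p(b_n).
\]

The value $\tilde h(t,\delta)$ vanishes unless the quadrant of $(t,\delta)$ meets $\Omega$. For each $\delta$, such points $t$ form a rectangle, on which $p_0$ is bounded below by (A2). On that rectangle, $\tilde h$ and $\bar h$ lie in $\cV(O_p(1))$. Parts (a) and (b) of Lemma \ref{quad} therefore give
\[
\Lambda(\tilde\mu)=(1-\varepsilon)\cL(\bar h)-\tfrac12(1-\varepsilon)^2\cQ(\bar h)+o_p(b_n).
\]

By \eqref{moments}, both $\sum_B|\theta^{B*}|^2$ and $\sum_B|\langle\zeta^B,\theta^{B*}\rangle|$ have mean at most $C_\eta b_n$. Using \eqref{replace}, and then the mass bound in \eqref{vague}, we obtain
\begin{equation}\label{lower}
\Lambda(\tilde\mu)=\sum_B\Big(\langle\zeta^B,\theta^{B*}\rangle-\tfrac12|\theta^{B*}|^2\Big)+o_*(b_n)\ge\sum_BJ_B^*-o_*(b_n).
\end{equation}
Since $\Lambda(\hat\mu)\ge\Lambda(\tilde\mu)$, the bounds \eqref{outside}, \eqref{upper} and \eqref{lower} imply
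\begin{equation}\label{key}
nH_{G^c}^2(\hat\mu)+\cQ_0(\ind_G\hat h-\bar h)=o_*(b_n).
\end{equation}

\medskip\noindent\textbf{Step 5: Averaging over the position of the grid.}
Let $\phi$ be bounded and Lipschitz, and put $u_n(x)=\E\phi(\hat h(x,\delta)/a_n)$. This function does not depend on $\tau$. The weights $g/p_0$ are bounded below on the whole square. So \eqref{key} implies that
\[
\sup_\tau\int_G\big|u_n(x)-\E\phi(\bar h(x,\delta)/a_n)\big|\,dx\longrightarrow0
\]
in the iterated limit of Step 1.

Suppose that $x\in A$ is at distance more than $\ell$ from $\partial A$. Then $x\in G$ for every $\tau$. If $\tau$ is uniform on $[0,1]^2$, the relative position $x'$ is uniform on $S$. With $Z$ standard normal, \eqref{patch} and Proposition \ref{clt} give
\[
\int\E\phi\big(\bar h(x,\delta)/a_n\big)\,d\tau=\E\phi\Big(\pm\Big(\frac{f_A}{w_A}\Big)^{1/3}\frac{Y_M(U)}{\sqrt{\log n}}\Big)\longrightarrow\E\phi\Big(\kappa\Big(\frac{f_A}{w_A}\Big)^{1/3}Z\Big).
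\]
In the iterated limit, the area of the excluded points tends to zero and $f_A/w_A\to f(x)/w(x)$. By Jensen's inequality,
\[
\int\big|u_n(x)-\E\phi(\sigma(x)Z)\big|\,dx\longrightarrow0 .
\]

Apply this to a countable convergence-determining family of functions $\phi$. Every subsequence then has a further subsequence along which $\hat h(x,\delta)/a_n\xrightarrow{d}N(0,\sigma^2(x))$ for almost every $x$. The limit is continuous, so the Kolmogorov distances tend to zero at these points. Dominated convergence completes the proof. \qed

\subsubsection{Proof of Theorem \ref{hell}}

By uniform consistency, $nH_G^2(\hat\mu)=(\frac14+o_p(1))\cQ(\ind_G\hat h)$. Proposition \ref{clt} and \eqref{tune} give
\[
\cQ_0(\bar h)=\sum_B2^M\|Y^B\|^2=(1+o_p(1))\,\kappa^2b_n\sum_B(f_A^2w_A)^{1/3}|B| .
\]
As $\ell\to0$ and then $\varepsilon\to0$, the last sum tends to $\int_\Omega(f^2w)^{1/3}$. By \eqref{key} and the triangle inequality for $\cQ_0^{1/2}$,
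\[
\Big(\frac{4nH^2(\hat\mu)}{b_n}\Big)^{1/2}-\kappa\Big(\int_\Omega(f^2w)^{1/3}\Big)^{1/2}\longrightarrow0
\]
in probability, in the iterated limit. The first term is tight by Lemma \ref{apriori} and does not depend on $\eta$. Hence the integral over $S$ is finite, and the theorem follows. \qed

\subsection{Proofs of Lemmas in Appendix \ref{pf2}}\label{pf3}

\subsubsection{Proof of Lemma \ref{emp}}

Rescale $B$ to the unit square. The observations in $E$ then have intensity at most $CN$, and $N\le Cn$. Let $\epsilon_i$ be independent random signs.

We use the contraction inequality in the form given in \cite{MZ}. For $1$-Lipschitz $\phi_i$ and arbitrary functionals $x_i$ and $\Psi$,
\[
\E\sup_u\Big\{\sum_i\epsilon_i\phi_i(x_i(u))+\Psi(u)\Big\}\le\E\sup_u\Big\{\sum_i\epsilon_ix_i(u)+\Psi(u)\Big\}.
\]
Together with symmetrization, it gives
\[
\E\sup_u\Xi(u)\le\E\sup_u\big\{2X(u)-\gamma N\|u\|^2\big\},\qquad X(u)=\sum_i\epsilon_i\ind_E(O_i)\frac{q\,u(T_i)}{p_0(O_i)} .
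\]

Complete the univariate Haar system by the constant function, to which we assign level $-1$. A tensor product of shape $(i,j)$, with $i,j\ge-1$, has support of area $2^{-i_+-j_+}$. Let $\cS$ be a set of shapes with $i,j\le C\log n$, and let $\Pi$ project onto the corresponding functions.

Completing the square gives
\[
2X(\Pi u)-\gamma N\|u\|^2\le\frac1{\gamma N}\sum_RX(\psi_R)^2,
\]
where the sum runs over those $R\in\cS$ whose coefficient is allowed to be nonzero. If there are $d$ of them, the right side has mean at most $Cd/\gamma$.

The indicator of a rectangle is a signed sum of four indicators of upper quadrants. Hence $|X(u-\Pi u)|\le4V\sup_z|X(k_z)|$, where $k_z$ is $\mathrm{Id}-\Pi$ applied to the indicator of an upper quadrant with corner $z$. Such an indicator has at most one nonzero coefficient of each shape, of size at most $2^{-(i_++j_+)/2}$. So
\[
\sup|k_z|\le C\log^2n,\qquad\|k_z\|^2\le s^2:=\sum_{(i,j)\notin\cS}2^{-i_+-j_+}.
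\]

Round $z$ to a grid of mesh $n^{-C'}$, with $C'$ large. This changes $k_z(T_i)$ by at most $1/n$, apart from an additional change of at most one when $T_i$ lies in the same grid row or column as $z$. The largest number of observations in a row or column has bounded mean. Bernstein's inequality and a union bound give
\[
\E\sup_z|X(k_z)|\le Cs\sqrt{N\log n}+C\log^3n .
\]
Altogether,
\[
\E\sup_u\Xi(u)\le Cd/\gamma+CVs\sqrt{N\log n}+CV\log^3n .
\]

For (a), take $\cS=\{i_++j_+\le l\}$ with $2^l\asymp\max\{1,(V^2\gamma^2N)^{1/3}\}$. Then $d\le C(l+1)2^l$ and $s^2\le C(l+1)2^{-l}$.

For (b), take $\cS=\{-1\le i,j<M\}$. Only shapes with $i=-1$ or $j=-1$ count toward $d$. Hence $d\le2^{M+1}$ and $s^2\le C2^{-M}$. \qed

\subsubsection{Proof of Lemma \ref{quad}}

By tightness, we may assume that $V_n$ is a constant. The suprema in Lemma \ref{emp} are nonnegative when $\phi(0)=0$, so Markov's inequality applies to them.

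For (a), put $\varrho(x)=\log(1+x)-x$. Then $\Lambda_E(\mu_n)=\cL(h_n)+nP_n\varrho(h_n/p_0)$. For $s\le1/2$, the function $\varrho$ is $2s$-Lipschitz on $[-s,s]$, and $h_n/p_0$ takes values in that interval w.h.p. Apply Lemma \ref{emp}(a) with $\gamma=1$ to Lipschitz extensions of $\pm\varrho/(2s)$. It gives $n(P_n-P)\varrho(h_n/p_0)=sO_p(b_n)$. Since $s$ is arbitrary, this term is $o_p(b_n)$. Finally, $nP\varrho(h_n/p_0)=-(\frac12+o_p(1))\cQ(h_n)$.

For (b), Lemma \ref{emp}(a) with $\phi(x)=\pm x$ gives $|\cL(h_n)|\le\gamma\,o_p(b_n)+\gamma^{-1/3}O_p(b_n)$ for every fixed $\gamma$. Let $\gamma\to\infty$.

For (c), Lemma \ref{emp}(b) with $\gamma=(\log n)^{-1/2}$ gives $|\cL(h_n)|=O_p(n^{1/3}\sqrt{\log n})$. \qed

\subsubsection{Proof of Lemma \ref{apriori}}

For $n^{1/3}\le K\le2n$, let $\mathcal M_K=\{\mu\in\mathcal M:nH^2(\mu)\le K\}$. Put
\[
\Theta_E(K)=\sup_{\mu\in\mathcal M_K}\big\{\Lambda_E(\mu)+c_0nH_E^2(\mu)\big\}.
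\]
This variable is nonnegative because $\mu_0\in\mathcal M_K$. Consider a \emph{cell} $E=B\times\{\delta\}$, where $B$ is a Whitney box. Put $q=\sup_Ep_0$ and $N=nq|B|\le Cn|B|$.

\medskip\noindent\textbf{Step 1: The sign constraint bounds the variation.}
Let $B'$ be the Whitney box diagonally adjacent to $B$ in the direction in which $p_\mu(\cdot,\delta)$ increases. Inside $B'$, we have $p_\mu(\cdot,\delta)\ge\sup_Ep_\mu$. Also $|B'|\asymp|B|$, and $p_0(\cdot,\delta)\asymp q$ on $B'$ by (A3). The bound $nH^2(\mu)\le K$, restricted to $B'$, therefore gives $\sup_Ep_\mu\le Cq(1+K/N)$.

On $B$, the function $p_\mu(\cdot,\delta)$ is a mixture of indicators of rectangles. Since $\mu\ge0$, the mass that contributes to this mixture is $\sup_Ep_\mu$. Hence, for all $\mu\in\mathcal M_K$,
\begin{equation}\label{var}
(p_\mu-p_0)/q\in\cV(V)\quad\text{and}\quad r_\mu\le V\ \text{ on }E,\qquad V=C(1+K/N).
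\end{equation}

\medskip\noindent\textbf{Step 2: Cells with $N\ge K^{3/5}$.}
Put $x=r_\mu-1\ge-1$. We have $\log r_\mu\le\phi(x):=2\log(1+x/2)$, and $\phi$ is $2$-Lipschitz on $[-1,\infty)$. For a small absolute constant $c_0\le1$,
\[
x-\phi(x)\ge\frac{cx^2}{1+|x|}\ge c_0(\sqrt{r_\mu}-1)^2+\frac{c'x^2}V .
\]
It follows that
\[
\Lambda_E(\mu)+c_0nH_E^2(\mu)\le n(P_n-P)\big(\ind_E\phi(x)\big)-\frac{c'}V\,nP(\ind_Ex^2).
\]
By \eqref{var} and Lemma \ref{emp}(a) with $\gamma\asymp1/V$,
\begin{equation}\label{cell}
\E\Theta_E(K)\le CVN^{1/3}\log n+CV\log^3n\le C|B|^{1/3}b_n+CK^{3/5}\log^3n .
\end{equation}
There are $O(\log^2n)$ such cells.

\medskip\noindent\textbf{Step 3: Cells with $N<K^{3/5}$.}
Applying (A3) along a chain of touching boxes from the center of $S$ gives $q\ge c|B|^C$. Thus \eqref{var} implies $\log r_\mu\le C\log(1/|B|)$ on $E$. We also have $1-r+c_0(\sqrt r-1)^2\le2$ for all $r\ge0$. Hence $\E\Theta_E(K)\le CN\log(1/|B|)$.

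The cells of this type with $|B|\ge n^{-2}$ contribute $O(K^{3/5}\log^3n)$ in total. The remaining ones contribute $O(1)$, since $N\le Cn|B|$.

\medskip\noindent\textbf{Step 4: Iteration.}
Summing over cells, we find that for any union $E$ of Whitney boxes,
\begin{equation}\label{sum}
\E\Theta_E(K)\le Cb_n\sum_{B\subseteq E}|B|^{1/3}+CK^{3/5}\log^5n .
\end{equation}
The sum over all Whitney boxes is finite. Since $\Lambda(\hat\mu)\ge0$, we have $c_0nH^2(\hat\mu)\le\Theta_S(K)$ on the event $\hat\mu\in\mathcal M_K$.

That event is certain for $K=2n$. By \eqref{sum} and Markov's inequality, it then holds w.h.p.\ for $K=n^{0.61}$, and then for $K=n^{0.37}$. For this last value, $K^{3/5}\log^5n=o(b_n)$. One more application gives $nH^2(\hat\mu)=O_p(b_n)$.

Part (a) is \eqref{sum} with $K=n^{0.37}$, because the sum over boxes outside $[\eta,1-\eta]^2$ is $O(\eta^{1/3})$.

For (b), only finitely many Whitney boxes meet $[\eta,1-\eta]^2$. So \eqref{var} holds on any rectangle in that square with $q=1$ and $V\le C_\eta$. The argument for the first inequality in \eqref{cell} applies to such a rectangle and gives the stated bound. \qed

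\end{document}
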